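# Flexible hyperbolic manifolds without totally geodesic hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\geq4$ we construct closed hyperbolic $n$-manifolds that contain no immersed closed totally geodesic hypersurface, but whose holonomy deforms in $\mathrm{SO}(n+1,1)$, $\mathrm{SO}(n,2)$, $\mathrm{PGL}(n+1,\mathbb R)$ and $\mathrm{PU}(n,1)$. The number of parameters can be made as large as desired. In particular, these manifolds carry families of flat conformal and convex projective structures that do not come from bending in any finite cover.

## 1. Introduction

The holonomy of a closed hyperbolic manifold $M$ of dimension $n\geq3$ is rigid in $\mathrm{Isom}(\mathbb H^n)$, but it may deform in a larger Lie group. The classical source of deformations is bending along an embedded totally geodesic hypersurface, studied by Johnson and Millson [JM]. One may ask whether such a hypersurface is needed. In dimension $3$ it is not, by the examples of Cooper, Long and Thistlethwaite [CLT]. We answer the question in all higher dimensions.

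**Definition.** Let $L$ be a Lie group containing $\mathrm{Isom}^+(\mathbb H^n)$. A closed orientable hyperbolic $n$-manifold $M$ is **$m$-flexible in $L$** if every neighborhood of its holonomy in $\mathrm{Hom}(\pi_1M,L)$ contains an $m$-dimensional analytic family of pairwise non-conjugate representations.

**Main Theorem.** *For all $n\geq4$ and $m\geq1$ there is a closed orientable hyperbolic $n$-manifold $M$ such that*

1. *$M$ contains no immersed closed totally geodesic hypersurface;*
2. *$M$ is $m$-flexible in each of $\mathrm{SO}(n+1,1)$, $\mathrm{SO}(n,2)$, $\mathrm{PGL}(n+1,\mathbb R)$ and $\mathrm{PU}(n,1)$.*

We know of no earlier example with $n\geq4$ that satisfies (1) and deforms in any of these groups. Arithmetic manifolds of the second type satisfy (1) in odd dimensions, but we are not aware of deformations of them. Non-arithmetic manifolds contain only finitely many totally geodesic hypersurfaces [FLMS, BFMS], but the manifolds of Gromov and Piatetski-Shapiro [GPS] always contain the one along which they are glued.

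Our deformations are supported on a branched hypersurface. Deformations of this kind go back to Apanasov [Ap]; see also Bart–Scannell [BS] and Monroe [Mo]. They were used on Gromov–Thurston manifolds in [GT, Ka, MST]. To destroy the totally geodesic hypersurfaces, we glue two incommensurable arithmetic manifolds as in [GPS], but along branched hypersurfaces. We then use a form of the angle rigidity of Fisher, Lafont, Miller and Stover [FLMS].

### 1.1. Geometric structures

Property (1) passes to finite covers, so none of the following structures can be obtained by bending a finite cover of $M$ along totally geodesic hypersurfaces.

**Corollary 1.** *The manifold $M$ carries an $m$-parameter family of flat conformal structures and an $m$-parameter family of properly convex projective structures. Its fundamental group is that of an $m$-parameter family of globally hyperbolic, spatially compact anti-de Sitter spacetimes of dimension $n+1$.*

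### 1.2. Twisted cohomology

For congruence manifolds of simplest type, Bergeron, Millson and Moeglin [BMM] showed that cohomology of small degree is spanned by totally geodesic cycles. The analogue for general lattices fails for the two modules that govern bending.

**Corollary 2.** *For $n\geq4$, the dimensions of $H^1(\pi_1M,\mathbb R^{n,1})$ and $H^1(\pi_1M,\mathrm{Sym}^2_0\mathbb R^{n,1})$ are unbounded among closed hyperbolic $n$-manifolds $M$ with no immersed closed totally geodesic hypersurface.*

Section 2 collects background and introduces the branched hypersurfaces. Section 3 contains the proof of the Main Theorem, and Section 4 the proofs of the corollaries.

## 2. Background and notations

Throughout, $n\geq4$. We write $\mathcal N_R(Z)$ for the $R$-neighborhood of $Z\subset\mathbb H^n$ and $\partial_\infty Z$ for its set of ideal points. A hyperplane is identified with its linear span when convenient.

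### 2.1. Two arithmetic groups

Let $k=\mathbb Q(\sqrt2)$. For $a\in\{1,3\}$ put
$$q_a=-\sqrt2\,x_0^2+x_1^2+\dots+x_{n-2}^2+y^2+az^2 .$$
Let $G_a$ be the group of $k$-rational orientation preserving isometries of the hyperboloid of $q_a$, and $\Theta_a$ its subgroup of integral points. Then $\Theta_a$ is a cocompact lattice. It is commensurated by the dense group $G_a$, and rational subspaces of $\mathbb H^n$ have cocompact stabilizers in it.

Put $P=\{z=0\}$ and $V=\{y=z=0\}$. With the coordinate $y+i\sqrt a\,z$ on $V^\perp$, the directions of rational lines form a subgroup $R_a$ of $\mathbb R/\pi\mathbb Z$. Since $\sqrt3\notin k$,
$$R_1\cap R_3=\{0,\pi/2\}.\tag{1}$$
The rotations about $V$ lying in $G_a$ are dense among all such rotations, and their angles belong to $R_a$.

### 2.2. Separability and orbit closures

Let $\Gamma$ be a torsion-free finite index subgroup of $\Theta_a$. Call a closed, path connected, quasiconvex set $Z\subset\mathbb H^n$ **periodic** if its stabilizer $\Gamma_Z$ acts cocompactly on it. The translates of a periodic set form a locally finite family. We use four facts.

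**(F1)** The group $\Gamma$ is virtually special, and its quasiconvex subgroups are separable [BHW]. Hence finite products of cosets of quasiconvex subgroups are profinitely closed [Mi]. So if a quasiconvex subgroup $A$ is disjoint from a finite union of such products, then so is some finite index subgroup containing $A$. In particular, suppose $A$ acts cocompactly on a periodic set $Z$ and $R>0$. Then there is a finite index subgroup $\Gamma'\supseteq A$ with $d(\gamma Z,Z)>R$ for all $\gamma\in\Gamma'\smallsetminus A$.

**(F2)** Let $A_1,\dots,A_s$ be a malnormal collection of quasiconvex subgroups of $\Gamma$. There are finite index subgroups $\dot A_i\leq A_i$ with the following property. If $\hat A_i\leq\dot A_i$ has finite index and is normal in $A_i$, then some finite index normal subgroup of $\Gamma$ meets each $A_i$ exactly in $\hat A_i$. This follows from Wise's malnormal special quotient theorem [Wi]; see [Sh1, §3].

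**(F3)** A closed, $\Gamma$-invariant, proper subset of the space of hyperplanes is a finite union of orbits of periodic hyperplanes [Ra, Sha, MS].

**(F4)** Let $Y,Z$ be periodic, with $\Gamma_Y$ non-elementary. Then either $\partial_\infty Y\subseteq\partial_\infty Z$, or $\partial_\infty Y\cap\partial_\infty Z$ is nowhere dense in $\partial_\infty Y$.

To see (F4), suppose the intersection has interior. That interior contains both fixed points of some loxodromic element of $\Gamma_Y$. By local finiteness a power of this element preserves $Z$, and iterating it gives the inclusion.

### 2.3. Books

A **fan** is a list of rotations $\rho_1,\dots,\rho_r\in G_a$ about $V$ whose angles $0\leq\phi_1<\dots<\phi_r<2\pi$ are distinct modulo $\pi$.

Let $H_N$ be the principal congruence subgroup of level $N\geq3$ in the integral orientation preserving isometry group of $P$. It does not depend on $a$. Let $e$ be the unit vector in the direction $y$. For $h\in H_N$, the number $q_a(he-e)$ lies in $N^2\mathcal O_k$, and its Galois conjugate lies in $[0,4]$. So either $he=e$ or $|q_a(he-e)|\geq N^4/4$. Thus the distance between distinct $H_N$-translates of $V$ tends to infinity with $N$.

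Glue $r$ copies of $\Sigma=H_N\backslash P$ along the image of $V$. The result has a developing map to $\mathbb H^n$ that sends the $j$-th copy of $P$ to $\rho_jP$ and the $j$-th copy of $H_N$ to $\rho_jH_N\rho_j^{-1}$.

Now cut $\Sigma$ along the image of $V$, and keep the component on the side $y>0$. Glue $r$ copies of this component along their entire boundaries. The resulting compact complex $\bar B_N$ depends only on $N$ and $r$. It maps locally isometrically into the previous complex, so its universal cover also develops into $\mathbb H^n$.

We call the image $B_N$, or any $G_a$-translate of it, a **book of level $N$**. Its $(n-1)$-dimensional strata are **pages**, and its $(n-2)$-dimensional strata are **bindings**. Each page has a type $j$ and a coorientation, inherited from $\rho_jP$. The $r$ pages at any binding are congruent to the half-hyperplanes $\rho_j(P\cap\{y\geq0\})$. Around a binding, their coorientations either all follow the cyclic order of the types or all oppose it.

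We always take $N$ sufficiently divisible. Then the holonomy group $C_N$ lies in $\Theta_a$, and every page of $B_N$ lies in a $\Theta_a$-translate of some $\rho_jP$.

**Lemma 3.** *Given a fan, there is $\kappa$ such that the following hold for all large $N$.*

1. *The developing map is an embedding and a quasi-isometric embedding, with constants independent of $N$. The convex hull of $B_N$ lies in $\mathcal N_\kappa(B_N)$.*
2. *The set $\partial_\infty B_N$ contains no nonempty open subset of the ideal sphere of a hyperplane.*

*Proof.* A geodesic of the universal cover develops to a broken geodesic. Its inner segments join distinct bindings, so they are long. Its angles are at least the smallest angle of the fan. The local-to-global principle for quasigeodesics gives (1).

It follows that, as $N\to\infty$, a pointed limit of books is empty, a hyperplane, or the union of the $r$ half-hyperplanes of a fan.

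Suppose (2) fails. Then the hull of $B_N$ contains half of a hyperplane, and by cocompactness it contains a whole hyperplane $Q$. A point within $\kappa$ of two different pages is at bounded distance from a binding. So $Q$ passes at bounded distance from a binding: otherwise it stays near a single page, and is then the hyperplane of that page, which contains bindings.

Center at such a point and let $N\to\infty$. We obtain a hyperplane whose ideal sphere is covered by the $r$ hemispheres of a fan. This is impossible, since the $\phi_j$ are distinct modulo $\pi$. $\square$

## 3. Proof of the Main Theorem

We first summarize the argument. We cut arithmetic manifolds for $q_1$ and $q_3$ along books with four pages, and glue them crosswise. A closed totally geodesic hypersurface in the result can meet the books only orthogonally. For a single orbit of books, only finitely many pieces of hypersurfaces have this property (Claim 2).

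We intercept these pieces with new books, placed sparsely in a $\mathbb Z^2$-cover, and remove the old books that are in their way (Claims 3 and 4). Since a book contains no hyperplane, the removal creates no new exceptions (Claim 5). Along with the new books we insert one book with many pages. It is not cut, and it carries the deformations.

### Notations

For each $a$ we fix two fans.

* The **cutting fan** has four pages, with consecutive angles $\alpha_a,\beta_a,\pi-\alpha_a,\pi-\beta_a$ in $(0,\pi)$. We require that none of $\alpha_a,\beta_a,\alpha_a\pm\beta_a$ lies in $\frac\pi2\mathbb Z$. So no two of its pages are coplanar or orthogonal.
* The **bending fan** has an odd number $r\geq\max(11,m+4)$ of pages, with angles close to $2\pi(j-1)/r$. How close is specified in Section 3.4.

Let $\kappa$ satisfy Lemma 3 for all these fans, and put $\delta=2\kappa+2$. Books at distance greater than $\delta$ have disjoint ideal sets, and the nearest point projection of one to the other has uniformly bounded diameter.

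A **system** is a collection of cutting books, of at most two fixed large levels, at mutual distance greater than $\delta$. The closures of its complementary components are convex, and we call them **chambers**.

If a hyperplane $Q$ meets the interior of a chamber $X$, we call $Y=Q\cap X$ a **plate**. A boundary point $y$ of $Y$ is **tame** if $Q$ is orthogonal to some page containing $y$. The plate is tame if all its boundary points are. In particular, a hyperplane that misses the system is a tame plate. Tameness passes to limits.

Bindings have dimension $n-2\geq2$, so a plate and its facets have no extreme points. Hence they are unbounded, and a plate is the convex hull of its ideal points.

### 3.1. Tame plates

**Claim 1.** *If the levels are large, then:*

* **(A1)** *There are $c,D>0$, depending only on the levels, such that every point of a tame plate is within $D$ of a point of that plate at distance at least $c$ from the system. We call such points* deep.
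* **(A2)** *Every tame plate of a single cutting book contains half of its hyperplane.*

A unit ball meets at most two facets of a tame plate. If it meets two, then $Q$ is orthogonal to two adjacent pages, and the facets make the same angle as these pages. So tame plates do not collapse: their pointed limits are convex sets of dimension $n-1$.

If (A1) fails, some such limit lies in a book, and hence in a single page. It therefore has a boundary point, which is a limit of tame points. So that page is orthogonal to itself or to an adjacent page, a contradiction.

A plate of a single book $B$ that is not contained in $\mathcal N_\kappa(B)$ leaves the convex hull of $B$, and so contains half of its hyperplane. Suppose then that there are tame plates inside $\mathcal N_\kappa(B_N)$ for arbitrarily large $N$. By Lemma 3 they have boundary points. Center at one and pass to a limit. The limit has at most two facets, so its ideal set has interior in the sphere of its hyperplane $Q$. It lies within $\kappa$ of the limiting pages, so $Q$ contains one of them. By tameness $Q$ is also orthogonal to one of them. This contradiction proves Claim 1.

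Fix a large level $N_0$, the same for both values of $a$. By (F1), choose a torsion-free finite index subgroup $\Gamma\leq\Theta_a$ such that the $\Gamma$-translates of the cutting book $B_{N_0}$ form a system $\mathcal F_0$. We call its members **old books**. Let $\mathcal D$ be the set of hyperplanes that miss $\mathcal F_0$.

For hyperplanes $Q,Q_0$, let $u$ be the restriction to $Q$ of the inner product with a unit normal of $Q_0$. We say that $Q$ is **$\varepsilon$-close** to $Q_0$ at $x\in Q$ if
$$\|u\|_x:=\big(u(x)^2+|\nabla u(x)|^2\big)^{1/2}\leq\varepsilon .$$

**Claim 2.**

* **(B1)** *The tame plates of $\mathcal F_0$ are periodic and form finitely many $\Gamma$-orbits.*
* **(B2)** *Given $c,\varepsilon>0$, there is $R$ with the following property. Suppose $x$ is at distance at least $c$ from $\mathcal F_0$, and lies in a plate whose boundary points within distance $R$ of $x$ are tame. Then either the plate is tame, or its hyperplane is $\varepsilon$-close at $x$ to a member of $\mathcal D$.*

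Meeting a cutting book is an open condition on hyperplanes, because a hyperplane that contains a binding has pages on both of its sides. So $\mathcal D$ is closed. By (F3), it consists of finitely many orbits of periodic hyperplanes.

Let $Y\subset Q$ be a tame plate with at least one facet. Then $Y$ contains no half of $Q$. Otherwise, far inside that half, $Q$ would be close to members of $\mathcal D$. By local finiteness it would be close to a single member. It would then equal that member, and $Y$ would have no facet.

Each facet $T$ of $Y$ lies in a page orthogonal to $Q$, so the normal $\nu_T$ of that page is a vector in $Q$. These vectors span $Q$. If not, some nonzero $w\in Q$ is orthogonal to all of them. Then the lines $y+\mathbb Rw$, for $y$ in the interior of $Y$, cross no facet hyperplane. The points where they leave the light cone fill an open subset of $\partial_\infty Q$, so $Y$ contains half of $Q$, a contradiction. In particular $Q$ is rational and $Y$ is periodic.

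Now let $(x_i,Q_i)\to(x,Q)$, where $x$ lies on no book. Suppose the plate of $Q_i$ through $x_i$ is tame within distance $i$ of $x_i$. Then the plate $Y$ of $Q$ through $x$ is tame.

Suppose $Y$ has a facet $T$. Choose an interior point of $T$, lying on no binding unless $T$ is a binding. This point is a limit of tame boundary points in the $Q_i$. So along a subsequence, $Q_i$ contains the normal $\nu_T$ of a page through $T$. Finitely many such normals span $Q$, so $Q_i=Q$ along a subsequence.

This proves (B2) by cocompactness. By (A1), every tame plate with a facet has a deep point within $D$ of its boundary, so the same argument shows that such plates form finitely many orbits. This finishes the proof of Claim 2.

### 3.2. A system without tame plates

**Claim 3.** *There are a level $N_1>N_0$, the same for both values of $a$, and a family $\mathcal Z$ consisting of finitely many $\Gamma$-orbits of books of level $N_1$, including a cutting book and a bending book, with the following properties.*

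* **(C1)** *For each tame plate $Y\subset Q$ of $\mathcal F_0$ there are a cutting book $Z\in\mathcal Z$ and a geodesic ray in the interior of $Y$. The ray meets $Z$ only at its initial point $p$, and gets arbitrarily far from $Z$. The point $p$ is interior to a page that is transverse and not orthogonal to $Q$.*
* **(C2)** *There are a finite index subgroup $\Gamma_1\leq\Gamma$ and a homomorphism $\varphi:\Gamma_1\to\mathbb Z^2$ that vanishes on the stabilizer of each member of $\mathcal F_0\cup\mathcal Z$, and has rank $2$ on the stabilizer of each tame plate of $\mathcal F_0$.*

For each orbit of tame plates, choose a representative $Y$ and a ray in its interior. Place the cutting fan so that one half-hyperplane crosses the ray near its start, obliquely to $Q$. Put the binding so far away that the other half-hyperplanes miss the closed ray, and shorten the ray so that it starts at the crossing.

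These conditions are open, so we can realize the position by some $g\in G_a$. We can also require that no $g\rho_jP$ be a $\Theta_a$-translate of the hyperplane of a tame plate, since those translates are locally finite. Choose elements $g$ satisfying this last requirement for one more cutting fan and for the bending fan.

Let $\mathcal Z$ consist of the $\Gamma$-orbits of the books $gB_{N_1}$. As $N_1\to\infty$, these books converge to the chosen fans in $\mathbb H^n\cup\partial_\infty\mathbb H^n$. So (C1) holds for large $N_1$.

We next check that, for large $N_1$, no tame plate $Y$ of $\mathcal F_0$ satisfies $\partial_\infty Y\subseteq\partial_\infty Z$ with $Z\in\mathcal F_0\cup\mathcal Z$. Such an inclusion gives $Y\subset\mathcal N_\kappa(Z)$.

* If $Z$ is old, then $Y$ is a tame plate of $Z$ alone. This contradicts (A2) and Lemma 3.
* Suppose it happens with $Z\in\mathcal Z$ for arbitrarily large $N_1$. By (B1) we may take $Y$ fixed. In the limit, $\partial_\infty Y$ is covered by the spheres of finitely many hyperplanes in the orbits $\Theta_ag\rho_jP$. By (F4), one of them is the hyperplane of $Y$, contrary to the choice of $g$.

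Fix $Y$. By (F4) and local finiteness, the pairs of distinct points of $\partial_\infty Y$ that lie in the ideal set of a common member of $\mathcal F_0\cup\mathcal Z$ form a closed nowhere dense set. So there is a loxodromic $x\in\Gamma_Y$ whose pair of fixed points is not of this kind. The members then fellow travel the axis of $x$ only for a bounded distance.

We construct a virtual character that is nonzero on $x$ and vanishes on the stabilizers of all members. The construction is a simple instance of the canonical retraction of Haglund and Wise [HW]; compare [Sh2].

Choose rational hyperplanes $T_1,T_2$ that are nearly orthogonal to the axis and cross it at distant points. Replace $x$ by a large power, so that the hyperplanes $x^jT_1$ and $x^jT_2$ alternate along the axis with large gaps. No member meets two of them. Consider the elements $\gamma\in\Gamma$ for which one of the following holds:

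* some $\gamma T_i$ meets the axis, but does not belong to $\langle x\rangle T_i$;
* $\gamma T_2$ meets $T_1$, or some $\gamma T_i$ crosses $T_i$;
* some member of $\mathcal F_0\cup\mathcal Z$ meets both $T_1$ and $\gamma T_2$.

By local finiteness, these elements form a finite union of products of cosets of $\langle x\rangle$, $\Gamma_{T_1}$, $\Gamma_{T_2}$ and the groups $\Gamma_Z$. This union misses $\langle x\rangle$. By (F1), it also misses a finite index subgroup $\Gamma'$ containing $x$.

In $\Gamma'\backslash\mathbb H^n$ the images of $T_1$ and $T_2$ are embedded and disjoint. Recording crossings defines a homomorphism
$$\Gamma'\to\langle s_1\rangle*\langle s_2\rangle=\mathbb Z/2*\mathbb Z/2,$$
under which $x$ maps to a conjugate of $s_1s_2$. The image of each member misses one of the two hypersurfaces, so its stabilizer has finite image. Passing to the preimage of $\langle s_1s_2\rangle$ gives the required character.

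Repeat the construction after adding the translates of the axis of $x$ to the family. This gives a second character, which vanishes on the powers of $x$ in its domain but not on $\Gamma_Y$.

Do this for each orbit of tame plates, and let $\Gamma_1$ be a finite index normal subgroup of $\Gamma$ on which all these characters are defined. The rational characters of $\Gamma_1$ that vanish on the stabilizers of all members form a $\Gamma$-invariant space. Its restriction to the stabilizer of each tame plate has rank at least $2$. There are finitely many $\Gamma_1$-orbits of tame plates, so a generic pair of integral characters satisfies (C2). This proves Claim 3.

For $Z\in\mathcal Z$, the **star** $Z^+$ is the union of $Z$ and all old books at distance at most $\delta$ from it. Stars are uniformly quasiconvex, and $\partial_\infty Z^+$ is the union of the ideal sets of the books in $Z^+$.

**Claim 4.** *Given $Z\in\mathcal Z$ and $S>0$, there is a subgroup $E\leq\ker\varphi$ that acts cocompactly on $U_Z:=EZ^+$, such that $U_Z$ is quasiconvex and:*

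* **(D1)** *distinct $E$-translates of $Z$ are at distance greater than $S$;*
* **(D2)** *in any ball of radius $S$, the set $U_Z$ is contained in a single $E$-translate of $Z^+$.*

This is the usual ping-pong argument for quasiconvex subgroups [Gi]. Let $C$ be the stabilizer of $Z$ in $\Gamma_1$, and let $B^1,\dots,B^s$ represent the $C$-orbits of old books in $Z^+$. Take $S'\gg S$. By (F1), choose a finite index subgroup $K_i$ of the $\Gamma_1$-stabilizer of $B^i$ that contains the $C$-stabilizer of $B^i$, and whose other elements move $Z$ by more than $S'$. Put $E=\langle C,K_1,\dots,K_s\rangle$. Then $E\leq\ker\varphi$ by (C2).

Consider the tree of groups with central vertex group $C$ and leaves $K_i$. A reduced path in its Bass–Serre tree gives a chain
$$Z_0,B_1,Z_1,\dots,B_l,Z_l$$
of translates of $Z$ and old books. Consecutive $Z_j$ are more than $S'$ apart, and consecutive $B_j$ are distinct.

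Distinct old books have bounded projections to each other. Hence the projections of $Z_{j-1}^+\smallsetminus B_j$ and $Z_j^+\smallsetminus B_j$ to $B_j$ lie in bounded neighborhoods of $Z_{j-1}$ and $Z_j$, respectively. Join a point of $Z_0^+\smallsetminus B_1$ to a point of $Z_l^+\smallsetminus B_l$ by the broken geodesic through its successive projections. This path has a segment of length at least $S'-O(1)$ near each $B_j$, and its backtracking is bounded independently of $S'$. For large $S'$ it is therefore a uniform quasigeodesic.

So $U_Z$ is quasiconvex, and two of its books that are not in a common star are at distance greater than $2S$. In a tree, books that are pairwise in a common star are all in one star. This proves Claim 4.

We now assemble the new system. Fix a Lipschitz $\varphi$-equivariant map $f:\mathbb H^n\to\mathbb R^2$. By (C2), the sets $f(Z)$ with $Z\in\mathcal Z$ have diameter at most some constant $b$.

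Take $S$ large, as specified below. Apply Claim 4 to representatives of the $\Gamma_1$-orbits in $\mathcal Z$, and extend the choice equivariantly. By (F1), choose a finite index normal subgroup $\Gamma_2\leq\Gamma_1$ such that distinct $\Gamma_2$-translates of each $U_Z$ are more than $2S$ apart.

For each $\Gamma_2$-orbit of tame plates of $\mathcal F_0$, take a book given by (C1). Add one more cutting book and one bending book from $\mathcal Z$. Call these books $Z_1,\dots,Z_J$. For a large prime $\ell$, put
$$\Gamma_3=\{\gamma\in\Gamma_2:\varphi(\gamma)\in\ell\,\varphi(\Gamma_2)\}.$$
By (C2), each $\Gamma_2$-orbit of tame plates is a single $\Gamma_3$-orbit.

Translate each $Z_j$, together with its plate and ray, by an element of $\Gamma_2$. We do this so that the sets $f(Z_j)+\varphi(\gamma)$, indexed by $j$ and by the value $\varphi(\gamma)\in\varphi(\Gamma_3)$, have mutual distances tending to infinity with $\ell$. Put
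$$U=\bigcup_j\Gamma_3U_{Z_j}.$$
For large $\ell$, properties (D1) and (D2) hold for $U$, with the centers of its stars in place of the translates of $Z$. We call these centers **new books**.

Let $\mathcal F$ consist of the new cutting books and of the old books that are not contained in $U$. This is a $\Gamma_3$-invariant system. The new bending books are disjoint from it and from one another.

**Claim 5.** *If $S$ is large, and $\ell$ is large in terms of $S$ and $\Gamma_2$, then $\mathcal F$ has no tame plate.*

Suppose that $Y\subset Q$ is a tame plate of $\mathcal F$. We obtain a contradiction in three steps.

*Step 1. Given $R$, if $S$ is large then $Y$ has a deep point at distance greater than $R$ from $U$.*

By (A1), it suffices to rule out $Y\subset\mathcal N_{R+D}(U)$. Suppose this inclusion holds for a sequence $S\to\infty$. Center at deep points, move them into a compact set by $\Gamma$, and pass to a limit.

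By (D2), the limit $U_\infty$ of $U$ is a star or a single old book. Indeed, if two old books of a star stay at bounded distance from the basepoint, so does its center. The limiting system consists of the old books outside $U_\infty$, together with the center of the star if that center is a cutting book. We obtain a tame plate $Y_\infty\subset\mathcal N_{R+D}(U_\infty)$ of this system.

An old book outside $U_\infty$ is more than $\delta$ away from each book of $U_\infty$, so its ideal set misses $\partial_\infty U_\infty$. Facets are unbounded, so $Y_\infty$ has no facet on such a book. Thus $Y_\infty$ is a whole hyperplane or a tame plate of a single book.

By (A2), $\partial_\infty Y_\infty$ contains an open subset of a sphere. This subset is covered by the ideal sets of countably many books, which contradicts Lemma 3 and Baire's theorem.

*Step 2. If $R$ is large, the point $x$ of Step 1 is an interior point of a tame plate $Y_0\subset Q$ of $\mathcal F_0$.*

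The systems $\mathcal F$ and $\mathcal F_0$ agree within distance $R$ of $x$. By (B2), either we are done, or $Q$ is $\varepsilon$-close at $x$ to some $Q_0\in\mathcal D$. In the second case we show that $Q=Q_0$.

Since stars are uniformly quasiconvex, there is $h\geq3$ with the following property. Consider a segment of length $h$ that starts at distance at least $h$ from a star, at an angle of at least $\pi/6$ from the direction to the convex hull of the star. Then the segment ends no closer to the star than it started.

Decrease $c$ so that the members of $\mathcal D$ are at distance at least $2c$ from $\mathcal F_0$. By (B1), we may choose $\varepsilon$ so small that the following holds. Wherever a hyperplane is $2e^h\varepsilon$-close to a member of $\mathcal D$, it is at distance at least $c$ from $\mathcal F_0$, is not $\varepsilon$-close to any other member, and does not support any other tame plate of $\mathcal F_0$ through that point. Take $R>h$ as in (B2), and $S>R+h$.

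Let $u$ be the function on $Q$ defined by $Q_0$, and suppose $u\neq0$. Along a geodesic from $x$ we have
$$u(t)=u(0)\cosh t+u'(0)\sinh t .$$
The directions in $Q$ with $u(0)u'(0)\geq0$ and $|u'(0)|\geq\frac12|\nabla u(x)|$ contain a cone of half-angle $\pi/3$. By (D2), at most one star is relevant near $x$. So one of these directions gives a segment of length $h$ whose endpoint $x'$ is again more than $R$ away from $U$.

This segment misses $U$. It is $2e^h\varepsilon$-close to $Q_0$, so it also misses the old books. Hence $x'\in Y$, and $\|u\|_{x'}\geq2\|u\|_x$. By (B2) and the choice of $\varepsilon$, we again have $\|u\|_{x'}\leq\varepsilon$. This can be repeated indefinitely, which is absurd. So $Q=Q_0$.

*Step 3. The plate $Y$ has a boundary point that is not tame.*

We first show that there is $h_0$, independent of $S$, with the following property for large $\ell$. Any two interior points of $Y_0$ at distance greater than $h_0$ from the new books can be joined, up to the $\Gamma_3$-stabilizer of $Y_0$, by a path in the interior of $Y_0$ that misses the new books.

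Let $\mathcal L\subset\mathbb R^2$ be the union of the $f$-images of the new books. It is a union of widely separated sets of diameter at most $b$.

Choose an element of the $\Gamma_1$-stabilizer of $Y_0$ with nonzero $\varphi$-value. Every point of $Y_0$ is at bounded distance from the axis of one of its conjugates in that stabilizer. Along this axis, $f$ is affine up to a bounded error. Follow the axis in the direction that leads away from the nearest part of $\mathcal L$. After a bounded length $h_0$, the value of $f$ has left that part for good. So each of our two points can be joined, avoiding the new books, to a point whose $f$-value is as far from $\mathcal L$ as we wish, provided $\ell$ is large.

Now take the quotient of $Y_0$ by its stabilizer in $\Gamma_2\cap\ker\varphi$. This is a connected space with a cocompact action of a rank two lattice in $\mathbb R^2$. Cover it by the translates of one compact connected set, chosen so that translates differing by a basis vector meet. The complement in a plane lattice of widely separated discs is connected. So any two points whose $f$-values are far enough from $\mathcal L$ are joined by a path whose $f$-image misses $\mathcal L$. A small perturbation puts the path in the interior. This proves the property.

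After translating by $\Gamma_3$, we may assume that $Y_0$ is one of the plates chosen in the construction, with its book $Z_j$ and its ray from $p$. Choose $p'$ on the ray with $d(p',Z_j)>h_0$. The length of $[p,p']$ is bounded independently of $S$. So for large $S$, all other new books are more than $h_0$ away from this segment.

Taking $R>h_0$, we conclude that $x$ and a $\Gamma_3$-translate of $p'$ lie in the same plate of $\mathcal F$. The corresponding translate of $p$ is then a boundary point of $Y$, and it is not tame by (C1). This proves Claim 5.

### 3.3. Gluing

For each $a$ and each large prime $\ell$, we now have a closed manifold $\Gamma_3\backslash\mathbb H^n$. It contains embedded quotients of cutting books of levels $N_0$ and $N_1$, and a bending book disjoint from them.

Let $v_i$ be the total volume of the pages of the cutting books of level $N_i$ in this manifold. As $\ell\to\infty$, the volume $v_1>0$ stays fixed and $v_0\to\infty$. So we can choose two such manifolds for $a=1$ and one for $a=3$, such that the ratio $v_1/v_0$ of the last lies between the other two ratios. These ratios are unchanged in finite covers.

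By (F1), pass to finite covers in which the stabilizer of each cutting book and each bending book $gB_N$ lies in $gC_Ng^{-1}$. The stabilizers of the cutting books form a malnormal collection, since the ideal sets of these books are disjoint.

For cutting books, the group $C_{N_i}\cong\pi_1\bar B_{N_i}$ does not depend on $a$. Choose a sufficiently deep finite index normal subgroup of it. By (F2), there are further covers in which every cutting book of level $N_i$ has this subgroup as its stabilizer.

By the choice of ratios, disjoint unions of copies of these covers give closed manifolds $M_1$ and $M_3$, for $a=1$ and $a=3$, with the same number of cutting books of each level. Pair these books. Paired books are identified by a map that preserves types and coorientations and is a rational isometry on each page.

Cut $M_1$ and $M_3$ along the cutting books. Glue each side of a page in $M_1$ to the opposite side of the corresponding page in $M_3$. Each pair of bindings gives two new bindings. Around each of them the four sectors alternate between $a=1$ and $a=3$, and the total angle is
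$$\alpha_a+\beta_{a'}+(\pi-\alpha_a)+(\pi-\beta_{a'})=2\pi,\qquad\{a,a'\}=\{1,3\}.$$
The gluing maps restrict to the same identification of the binding. So the result is a closed orientable hyperbolic manifold. Let $M$ be a component of it that contains a bending book.

Suppose that $M$ contains an immersed closed totally geodesic hypersurface, and let $Q$ be a lift of it to $\mathbb H^n$. The universal cover of $M$ is tiled by chambers of the systems $\mathcal F$, each with its own rational structure.

Every plate of $Q$ has a cocompact stabilizer in the group of its chamber, and its ideal points span $Q$. Hence $Q$ is spanned by the images of the rational maps $\gamma^2-1$, for $\gamma$ in this stabilizer. So $Q$ is rational for each chamber whose interior it meets. We show that all plates of $Q$ are tame.

Suppose first that $Q$ contains a binding. In the normal plane, $Q$ is a line. Each of its two rays is rational for every closed sector containing it.

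* The rays cannot lie in opposite sectors. Such sectors have the same value of $a$, and their sets of rational directions are cosets of $R_a$. These cosets differ by the angle of the sector between them, which does not belong to $R_a$ by (1).
* In particular, neither ray is a page. Otherwise that ray would lie in two closed sectors, one of which is opposite to a sector containing the other ray.
* So the rays lie in adjacent sectors. By (1), $Q$ is orthogonal to the page they share.

Thus $Q$ contains no page, and it is tame along any binding that it contains.

Suppose next that $Q$ crosses the interior of a page with unit normal $\nu$. Write a normal of $Q$ as $w+t\nu$, where $w\neq0$ is a rational vector in the hyperplane of the page. Rationality on the side $a=1$ gives $t\in k$. Rationality on the side $a=3$ gives $t\in\sqrt3\,k$. So $t=0$, and $Q$ is orthogonal to the page. If $Q$ meets a binding transversely, it crosses the interiors of the adjacent pages, so it is tame there too.

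Hence $Q$ has a tame plate, contrary to Claim 5. This proves part (1) of the Main Theorem.

### 3.4. Bending along a book

For a unit spacelike vector $\nu\in\mathbb R^{n,1}$, define $X(\nu)$ in the Lie algebra of $L$ as follows.

* For $\mathrm{SO}(n+1,1)$ and $\mathrm{SO}(n,2)$, it is $\nu\wedge e_\infty$, where $e_\infty$ spans the extra line. In these cases put $\mu=1$.
* For $\mathrm{PGL}(n+1,\mathbb R)$, it is the orthogonal projection onto $\nu$. For $\mathrm{PU}(n,1)$, it is $i$ times this projection. In these cases put $\mu=2$.

Consider the lifts to $\mathbb H^n$ of one bending book in $M$, and let $t\in\mathbb R^r$. To a crossing of a page of type $j$ with coorienting normal $\nu$, assign the element $\exp(\pm t_jX(\nu))$. The sign records the direction of the crossing.

For $\gamma\in\pi_1M$, choose a generic path from a basepoint $o$ to $\gamma o$. Let $\rho_t(\gamma)$ be the ordered product of the elements assigned to its crossings, followed by $\gamma$. This defines a representation provided that the product around each binding is trivial.

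Up to conjugation, that product is $\Phi(t)$ or $\Phi(-t)$, where
$$\Phi(t)=\exp(t_1X_1)\cdots\exp(t_rX_r)$$
and the $X_j$ correspond to the normals of the bending fan. The $X_j$ span a space $\mathfrak m$ of dimension $\mu+1$. The sum $\mathfrak{so}(2)\oplus\mathfrak m$ is a Lie algebra, with an involution that is $-1$ on $\mathfrak m$. So $\Phi(-t)=1$ if and only if $\Phi(t)=1$.

We have
$$\log\Phi(t)=\sum_jt_jX_j+\tfrac12\sum_{i<j}t_it_j[X_i,X_j]+O(|t|^3).$$
The $\mathfrak m$-component is a submersion at $0$. Its zero set is a manifold tangent to
$$K=\Big\{t:\sum_jt_jX_j=0\Big\},\qquad\dim K=r-\mu-1 .$$
The space $K$ is defined by $\sum_jt_je^{i\mu\phi_j}=0$, together with $\sum_jt_j=0$ when $\mu=2$. On this manifold, the $\mathfrak{so}(2)$-component is a nonzero multiple of $A(t)+O(|t|^3)$, where
$$A(t)=\sum_{i<j}t_it_j\sin\mu(\phi_j-\phi_i).$$
For $t\in K$, the number $A(t)$ is twice the signed area of the closed polygon with edges $t_je^{i\mu\phi_j}$.

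For the regular fan, a polygon with edges $\sum_lc_le^{il\phi_j}$ has
$$A=\frac r2\sum_l|c_l|^2\cot(\pi l/r).$$
The vector $t_j=\cos((\mu-1)\phi_j)$ lies in $K$ and has frequencies $1$ and $2\mu-1$, so it gives $A>0$. The vector $t_j=\cos((\mu+1)\phi_j)$ lies in $K$ and has frequencies $-1$ and $2\mu+1$ with equal coefficients, so it gives $A<0$. Thus $A|_K$ is indefinite. We choose the bending fan so close to the regular one that this remains true for both values of $\mu$.

An indefinite quadratic form has a zero at which its differential does not vanish. Rescale by $t\mapsto st$ and apply the implicit function theorem near such a zero. We obtain an analytic family of solutions of $\Phi(t)=1$ that accumulates at $0$ and has dimension $r-\mu-2\geq m$.

It remains to distinguish these representations. Each complementary region of the lifted book is adjacent to two pages in different hyperplanes. The stabilizer of each page is Zariski dense in the isometry group of its hyperplane [GPS, 1.7]. So the stabilizer of the region is Zariski dense in $\mathrm{SO}(n,1)$, and has finite centralizer in $L$.

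All the $\rho_t$ agree on the stabilizer of the region containing $o$. So a conjugacy between two of them belongs to that finite centralizer. If $\rho_t=\rho_{t'}$ with $t,t'$ small, compare the two representations on the stabilizers of successive adjacent regions. This gives $t_j=t'_j$ for every $j$.

Hence the map from $t$ to the conjugacy class of $\rho_t$ is finite-to-one. The centralizer acts on the family by $t\mapsto\pm t$, so the map is injective near any small nonzero solution. This proves part (2), and completes the proof of the Main Theorem. $\square$

## 4. Applications

### 4.1. Geometric structures

*Proof of Corollary 1.* By the Ehresmann–Thurston principle, representations close to the holonomy of $M$ in $\mathrm{SO}(n+1,1)$ and $\mathrm{PGL}(n+1,\mathbb R)$ are holonomies of flat conformal and projective structures on $M$. The projective structures are properly convex by Koszul's openness theorem [Ko]. Nearby representations in $\mathrm{SO}(n,2)$ are holonomies of globally hyperbolic, spatially compact anti-de Sitter spacetimes, by Barbot [Ba]. The Main Theorem supplies $m$-parameter families in each case. $\square$

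### 4.2. Twisted cohomology

*Proof of Corollary 2.* The elements $X(\nu)$ belong to the module $\mathbb R^{n,1}$ when $\mu=1$. In the projective case they belong, modulo scalars, to $\mathrm{Sym}^2_0\mathbb R^{n,1}$. For $t\in K$, summing the terms $\pm t_jX(\nu)$ along paths defines a cocycle.

If this cocycle is a coboundary, then there is an equivariant assignment of a vector to each complementary region of the lifted book, with jumps $t_jX(\nu)$ across the pages. Each of these vectors is fixed by a Zariski dense subgroup, and is therefore zero. So $t=0$. The two cohomology groups thus have dimensions at least $r-2$ and $r-3$, and $r$ is arbitrary. $\square$

The deformations above branch along closed totally geodesic submanifolds of codimension two, and our method depends on them. This leaves the following problem open.

**Question.** For $n\geq4$, is there a closed hyperbolic $n$-manifold that deforms in one of these four groups and has no immersed closed totally geodesic submanifold of codimension one or two?
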